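# Quantum Ergodicity of Spin-Boson Models and an Obstruction to Their Diagonalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a qubit coupled to two or more bosonic modes can thermalize them, in the sense of quantum ergodicity: almost all eigenvectors equidistribute on their energy shell. This holds in two regimes. The first is the high-energy limit of one fixed Hamiltonian, obtained by adding an arbitrarily small quadratic term to any two-level spin-boson model with non-diagonal coupling and non-resonant frequencies. For such a Hamiltonian, no unitary that changes the boson number operator only slightly can achieve an $\mathrm N$-diagonalization, however weak the couplings are. The second regime is the slow-mode limit of the standard linear model, with any finite number of qubits, above an explicit energy. No randomness is used and no classical chaos is assumed. The limiting dynamics consists of harmonic motions that branch at Landau–Zener crossings. We show that this dynamics is mixing, and we use the Ax–Schanuel theorem to prove that distinct branches almost never meet again.

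## 1 Introduction

**Diagonalization of spin-boson models.** Spin-boson Hamiltonians describe, among many other systems, the internal states of trapped ions coupled to their vibrations [CZ]. A basic question is whether the two can be decoupled. A Hamiltonian is called $\mathrm N$-*diagonal* if it commutes with the boson number operator $\mathrm N$.

Bru, Metraud and de Siqueira Pedra [BMP] study models in which each mode is attached to its own quantum system. With a double-commutator flow they make such a model $\mathrm N$-diagonal, up to an error that is cubic in the coupling. Their unitary is approximately a displacement. It changes $\mathrm N$ by an operator whose relative bound tends to zero with the coupling. They propose to iterate the construction towards an exact diagonalization, and they point to the complete spectral diagonalization of spin-boson models as an open problem.

**Thermalization.** In an ion crystal, each qubit is coupled to several modes. One then expects the opposite of decoupling, namely eigenstate thermalization [De, Sr]: a typical eigenvector should look like the microcanonical state. Thermalization of one spin coupled to a few modes has been observed with trapped ions [CPWS]. It has been studied numerically for Dicke models [KI, Vi]. With one qubit and one mode, by contrast, the model is solvable [Br].

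The mathematical form of this expectation is quantum ergodicity. The classical theorems [Sh, Ze, CdV, HMR] and their matrix-valued version [BG] deduce it from ergodicity of a Hamiltonian flow. They do not apply here, since the flows are harmonic and the levels cross. We know of no earlier proof of quantum ergodicity for a spin-boson model with a fixed finite number of levels and modes.

**Main results.** Let $M\ge 2$ modes have rationally independent frequencies $\omega_k>0$, and set $\phi(g)\doteq\sum_k g_k(a_k+a_k^*)$. We consider
$$
\mathrm H_\kappa\doteq h\otimes\mathbf 1+\sum_{k=1}^M\big(\omega_k\mathbf 1\otimes a_k^*a_k+X_k\otimes a_k+X_k^*\otimes a_k^*\big)+\kappa\,\sigma_z\otimes\phi(g)\phi(g')\tag{1}
$$
for a qubit, and
$$
\mathrm H^{(\varepsilon)}\doteq h\otimes\mathbf 1+\sum_{k=1}^M\big(\varepsilon\omega_k\mathbf 1\otimes a_k^*a_k+X_k\otimes(a_k+a_k^*)\big)\tag{2}
$$
for a $D$-level system with commuting self-adjoint $X_k$. Here $h=h^*$. The last term of (1) is a spin-dependent trap deformation, of the kind found at second order in the Lamb–Dicke parameter. The standard spin-boson model is (2) with $X_k=g_k\sigma_z$ and $h=\Delta\sigma_x$. We prove the following.

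- If some $X_k$ is not diagonal, then $\mathrm H_\kappa$ is quantum ergodic at high energy for all small $\kappa>0$ outside a countable set (Theorem 3.2). The matrices $X_k$ may be arbitrarily small.
- Any unitary that makes this $\mathrm H_\kappa$ $\mathrm N$-diagonal changes $\mathrm N$ by a definite fraction of its size. This fraction does not vanish with the couplings (Corollary 3.3).
- As $\varepsilon\to0$, $\mathrm H^{(\varepsilon)}$ is quantum ergodic above an explicit energy (Theorem 3.4).

In both models, states also relax to the microcanonical state. The second statement does not contradict [BMP], whose class does not contain (1). It shows that their program cannot be extended to (1), even at arbitrarily small coupling.

We do not treat the purely linear model with fixed frequencies at high energy. We obtain no rates of convergence, and a set of eigenvectors of density zero may be exceptional.

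**Branching dynamics.** Both models are semiclassical matrix Schrödinger operators with avoided crossings of size $\sqrt\hbar$. Hagedorn and Joye [HJ] analyzed the passage of a wave packet through such a crossing. The resulting random walk is known as surface hopping [TP]. Fermanian Kammerer and Lasser [FL] justified it when trajectories reach the crossing once, and they note that interference can invalidate it afterwards.

The closest earlier result is due to Jakobson, Safarov and Strohmaier [JSS]. They deduce quantum ergodicity of ray-splitting billiards from assumed properties of a branching dynamics, and we follow their general strategy. Our main task is to prove the required properties for (1) and (2). In particular, we exclude interference over arbitrarily many crossings. This problem resembles the non-periodicity condition in two-term Weyl asymptotics, and we solve it with Ax's transcendence theorem [Ax].

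**Structure of the paper.** Section 2 introduces a class of operators containing both models, and Section 3 states the results. Section 4 studies the classical branching dynamics and Section 5 the quantum dynamics. Section 6 verifies the hypotheses for (1) and (2).

**General notation.** The symbol $\doteq$ marks a definition, and $C$ denotes constants that may change. We write $|s\rangle$, $s=1,\dots,D$, for the standard basis of $\mathbb C^D$. For $\zeta\in(\mathbb C^\times)^M$ and $m\in\mathbb Z^M$, we set $\zeta^m\doteq\prod_k\zeta_k^{m_k}$.

## 2 Spin-Boson Models as Matrix Schrödinger Operators

### 2.1 Bosonic fields and observables

We identify the Fock space with $L^2(\mathbb R^M)$, with position $Q$ and momentum $P=-i\nabla$. Thus $a_k=(\omega_kQ_k+iP_k)/\sqrt{2\omega_k}$ and $\mathrm N=\sum_ka_k^*a_k$. The vacuum is $\Omega$. For $\hbar\in(0,1]$ and $x=(q,p)\in\mathbb R^{2M}$, put
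$$
W(x)\doteq e^{i(p\cdot Q-q\cdot P)/\sqrt\hbar},\qquad \varphi_x\doteq W(x)\Omega .
$$
A function $A$ on $\mathbb R^{2M}$ with values in the $D\times D$ matrices has the anti-Wick quantization
$$
\mathrm{Op}_\hbar(A)\doteq(2\pi\hbar)^{-M}\int A(x)\otimes|\varphi_x\rangle\langle\varphi_x|\,dx .
$$
This map is positive and unital. Hence $A\mapsto\langle\psi,\mathrm{Op}_\hbar(A)\psi\rangle$ is given by a positive matrix-valued measure, the Husimi measure of $\psi$.

We identify functions on $\mathcal X\doteq\mathbb R^{2M}\times\{1,\dots,D\}$ with diagonal matrix functions, and we give $\mathcal X$ Lebesgue measure. For $y=(x,s)\in\mathcal X$, set $\psi_y\doteq|s\rangle\otimes\varphi_x$.

### 2.2 Levels and walls

Let $M,D\geq2$. Let $U_1,\dots,U_D$ be real quadratic polynomials on $\mathbb R^M$ with positive definite Hessians, and put $E_s(q,p)\doteq\frac12|p|^2+U_s(q)$. Let $V$ be an affine function on $\mathbb R^{2M}$ with Hermitian matrix values, and let $V_0$ be a Hermitian matrix. We study
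$$
K_\hbar\doteq\sum_s|s\rangle\langle s|\otimes E_s(\sqrt\hbar Q,\sqrt\hbar P)+\sqrt\hbar\,V(\sqrt\hbar Q,\sqrt\hbar P)+\hbar V_0.\tag{3}
$$
This operator is self-adjoint on $\mathcal D(\mathrm N)$ and has compact resolvent.

Let $c_s$ be the minimum point of $U_s$. Let $w_{s,k}$ be orthonormal eigenvectors of its Hessian, with eigenvalues $\nu_{s,k}^2$. The amplitudes and mode energies of *level* $s$ are
$$
u_{s,k}\doteq\nu_{s,k}\,w_{s,k}\cdot(q-c_s)+i\,w_{s,k}\cdot p,\qquad J_{s,k}\doteq\tfrac12|u_{s,k}|^2 .
$$
Then $E_s=\min U_s+\sum_kJ_{s,k}$. The Hamiltonian flow $\Phi^s_t$ of $E_s$ multiplies $u_{s,k}$ by $e^{-i\nu_{s,k}t}$.

We write $E(x,s)\doteq E_s(x)$. The microcanonical state at energy $e$ is
$$
\mu_e(A)\doteq\frac{\sum_s\int A_{ss}(x)\,\delta(E_s(x)-e)\,dx}{\sum_s\int\delta(E_s(x)-e)\,dx}.
$$

**Condition 2.1.**

**C1.** For each $s$, the frequencies $\nu_{s,1},\dots,\nu_{s,M}$ are linearly independent over $\mathbb Q$.

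**C2.** For $r\ne s$, the difference $U_r-U_s$ is a non-constant affine function, or a product of two affine functions with linearly independent gradients. The one or two hyperplanes $\Gamma$ forming its zero set are the *walls* between $s$ and $r$. We also call $\Sigma\doteq\Gamma\times\mathbb R^M$ a wall. For fixed $s$, different values of $r$ give different walls. The normal of a wall between $s$ and $r$ is not orthogonal to any $w_{s,k}$ or $w_{r,k}$.

**C3.** There is $e_0\ge\max_s\min U_s$ such that the pairs of levels having an effective wall form a connected graph on $\{1,\dots,D\}$.

Here a wall $\Sigma$ between $s$ and $r$ is called *effective* if it has the following three properties.

- It meets every energy shell above $e_0$.
- $V_{sr}$ does not vanish identically on it.
- If measurable functions satisfy $F_s(J_s)=F_r(J_r)$ a.e. on $\Sigma\cap\{E_s>e_0\}$, then there is one function $F$ with $F_s(J_s)=F(E_s)$ a.e. on $\{E_s>e_0\}$ and $F_r(J_r)=F(E_r)$ a.e. on $\{E_r>e_0\}$.

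## 3 Main Results

### 3.1 Thermalization of matrix Schrödinger operators

**Theorem 3.1 (Quantum ergodicity and relaxation).** *Assume Condition 2.1.*

*(i) Let $(\psi_j)$ be any orthonormal eigenbasis of $K_\hbar$, with eigenvalues $e_j$. Let $I\subset(e_0,\infty)$ be a compact interval of positive length. For every bounded continuous matrix function $A$,*
$$
\lim_{\hbar\to0}\frac1{\#\{j:e_j\in I\}}\sum_{e_j\in I}\big|\langle\psi_j,\mathrm{Op}_\hbar(A)\psi_j\rangle-\mu_{e_j}(A)\big|^2=0 .
$$

*(ii) Let $\varrho\in C_c(\mathcal X)$ be a probability density supported in $\{E>e_0\}$. Let $\hat\varrho\doteq\int\varrho(y)|\psi_y\rangle\langle\psi_y|\,dy$. For every bounded continuous $f$ on $\mathcal X$,*
$$
\lim_{t\to\infty}\lim_{\hbar\to0}\mathrm{Tr}\big(\hat\varrho\,e^{itK_\hbar/\hbar}\,\mathrm{Op}_\hbar(f)\,e^{-itK_\hbar/\hbar}\big)=\int\varrho(y)\,\mu_{E(y)}(f)\,dy .
$$

**Proof.** Assertion (ii) follows from Theorems 4.6 and 5.4. Assertion (i) is proved in Section 5.3. ∎

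### 3.2 A fixed Hamiltonian with arbitrarily small coupling

Let $g,g'\in(0,\infty)^M$ be linearly independent. Put $\alpha_k\doteq\sqrt{2\omega_k}\,g_k$, $\beta_k\doteq\sqrt{2\omega_k}\,g'_k$ and $z_k\doteq(\omega_kq_k+ip_k)/\sqrt{2\omega_k}$. For small $\kappa$, the operator $\hbar\mathrm H_\kappa$ has the form (3), with
$$
U_\pm=\tfrac12\sum_k\omega_k^2q_k^2\pm\kappa(\alpha\cdot q)(\beta\cdot q),\qquad V=\sum_k(X_kz_k+X_k^*\bar z_k),\qquad V_0=h-\tfrac12\sum_k\omega_k.\tag{4}
$$

**Theorem 3.2 (Quantum ergodicity at high energy).** *There are $\kappa_0>0$ and a countable set $\mathcal N$, depending only on $\omega,g,g'$, with the following property. Let $\kappa\in(0,\kappa_0)\setminus\mathcal N$, and suppose that some $X_k$ is not diagonal.*

*Then every orthonormal eigenbasis $(\psi_j)$ of $\mathrm H_\kappa$, ordered by its eigenvalues $\lambda_j$, has a subsequence of density one along which*
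$$
\langle\psi_j,\mathrm{Op}_{1/\lambda_j}(A)\psi_j\rangle\longrightarrow\mu_1(A)
$$
*for all bounded continuous $A$. Moreover, Theorem 3.1 (ii) holds for the dynamics $e^{-it\mathrm H_\kappa}$, with $e_0=0$.*

The proof is in Section 6.1. Any unitary that maps an eigenbasis to a Fock basis makes $\mathrm H_\kappa$ $\mathrm N$-diagonal. The real question is therefore whether this can be done by a dressing of the bosons. The next result says that it cannot.

**Corollary 3.3 (No perturbative $\mathrm N$-diagonalization).** *Under the hypotheses of Theorem 3.2, let $\mathrm U$ be any unitary such that $\mathrm U\mathrm H_\kappa\mathrm U^*$ commutes strongly with $\mathrm N$. Then*
$$
\sup_{\psi\ne0}\frac{\|(\mathrm U^*\mathrm N\mathrm U-\mathrm N)\psi\|}{\|(\mathrm N+1)\psi\|}\ge c(\kappa),
$$
*where $\psi$ ranges over the intersection of the two domains. The constant $c(\kappa)$ does not depend on $h$, $X_k$ or $\mathrm U$, and*
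$$
\lim_{\kappa\to0}c(\kappa)^2=\frac{M\sum_k\omega_k^{-2}-(\sum_k\omega_k^{-1})^2}{M\big(\sum_k\omega_k^{-2}+(\sum_k\omega_k^{-1})^2\big)}>0 .
$$

The proof is also in Section 6.1.

### 3.3 The linear model with slow modes

In (2), let $X_k=\mathrm{diag}(\xi_{1,k},\dots,\xi_{D,k})$ be real. With $\hbar=\varepsilon^2$, the operator $\varepsilon\mathrm H^{(\varepsilon)}$ has the form (3), with
$$
U_s=\sum_k\big(\tfrac12\omega_k^2q_k^2+\sqrt{2\omega_k}\,\xi_{s,k}\,q_k\big),\qquad V=h,\qquad V_0=-\tfrac12\sum_k\omega_k .\tag{5}
$$
Note that $\min U_s=-b_s$, where $b_s\doteq\sum_k\xi_{s,k}^2/\omega_k$.

**Theorem 3.4 (Quantum ergodicity of the linear model).** *Assume that each $X_k$ has simple spectrum and that no three of the points $\xi_s\in\mathbb R^M$ are collinear. Assume also that the pairs with $h_{sr}\neq0$ form a connected graph. Then both assertions of Theorem 3.1 hold for $K_\hbar=\varepsilon\mathrm H^{(\varepsilon)}$, with*
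$$
e_0=\max_{s\ne r,\ h_{sr}\ne0}\left\{\frac{\big(\sum_k(\xi_{s,k}-\xi_{r,k})\,\xi_{s,k}/\omega_k\big)^2}{\min_k(\xi_{s,k}-\xi_{r,k})^2/\omega_k}-b_s\right\}.
$$

The proof is in Section 6.2.

**Example: the standard spin-boson model.** Take $X_k=g_k\sigma_z$ and $h=\Delta\sigma_x$, with $\Delta\neq0$ and all $g_k\ne0$. With $b\doteq\sum_kg_k^2/\omega_k$, we get $e_0=b^2/\min_k(g_k^2/\omega_k)-b$. This threshold is sharp for relaxation; see Remark 6.1.

**Example: trapped ions.** For any finite number of qubits, take $X_k=\sum_jg_{jk}\sigma_z^{(j)}$ and $h=\sum_j\Delta_j\sigma_x^{(j)}$, with all $\Delta_j\ne0$. No three vertices of a cube are collinear. Hence the hypotheses hold for almost every matrix $(g_{jk})$.

## 4 The Classical Branching Dynamics

In Sections 4 and 5 we assume C1 and C2. Condition C3 is assumed in Sections 4.3 and 5.3.

### 4.1 Histories

Let $\mathcal S$ be the set of $(q,p)$ such that $q$ lies on two different walls, or $q$ lies on a wall and $p$ is tangent to it. It is a finite union of affine subspaces of codimension two.

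A *path* from $(x,s)$ follows $\Phi^s$ until it meets a wall between $s$ and some $r$, at a point $x_*=(q_*,p_*)\notin\mathcal S$. By C2, $r$ is unique. The path then continues from $x_*$ on level $s$ with probability
$$
\varpi(x_*)\doteq\exp\left(-\frac{2\pi|V_{sr}(x_*)|^2}{|p_*\cdot\nabla(U_r-U_s)(q_*)|}\right),\tag{6}
$$
and on level $r$ with probability $1-\varpi(x_*)$. Expression (6) is symmetric in $s$ and $r$. The energy $E$ is constant along paths. A path stops if it reaches $\mathcal S$ or if its crossing times accumulate.

A *history* of duration $t$ is a path defined on $[0,t]$ that neither starts nor ends on a wall. Its weight $p_\gamma$ is the product of the probabilities of its choices. We set
$$
\mathcal P_tf(y)\doteq\sum_{\gamma:\,\gamma(0)=y}p_\gamma f(\gamma(t)),
$$
where the sum runs over histories of duration $t$.

All crossings in a history are transversal. So a history persists when $y$ moves slightly, and its crossing times and its end point depend analytically on $y$. Countably many such local families contain all histories.

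Each crossing time has derivative $-1$ along the initial flow. Hence the points $y$ from which some path lies on a wall at a prescribed time form a null set. It follows that $\mathcal P_{t+t'}=\mathcal P_t\mathcal P_{t'}$ almost everywhere.

Fix $e_1$ and put $\mathcal X_1\doteq\{E\le e_1\}$. Let $v$ bound the speed $|\dot x|$ on $\mathcal X_1$. For small $\delta>0$, choose a continuous $\chi:\mathbb R^{2M}\to[0,1]$ such that
$$
\int(1-\chi)\,dx\le C\delta^2,\qquad \chi(x)=0\ \text{ if }(x,s)\in\mathcal X_1\text{ for some }s\text{ and }\mathrm{dist}(x,\mathcal S)\le2v\delta .\tag{7}
$$
If $y=(x,s)\in\mathcal X_1$ and $\chi(x)\ne0$, then all paths from $y$ stay at distance at least $v\delta$ from $\mathcal S$ up to time $\delta$. At their crossings the normal velocity is bounded below, while $\ddot q$ is bounded. So successive crossings of one wall are separated by a fixed time. There are thus only finitely many such paths, and none of them stops.

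**Lemma 4.1 (The Markov semigroup).** *We have $\mathcal P_t1=1$ a.e., and $\int\mathcal P_tf\le\int f$ for $f\ge0$. In particular, $\mathcal P_t$ is a contraction on $L^2(\mathcal X)$. For fixed $t>0$, $\delta=t/n$ and bounded $f$,*
$$
\|\mathcal P_tf-(\chi^2\mathcal P_\delta)^nf\|_{L^1(\mathcal X_1)}\le C\|f\|_\infty\,\delta.\tag{8}
$$

**Proof.** At a wall, the two Hamiltonian vector fields have the same $q$-component. They therefore have the same flux through the wall, and the local maps $y\mapsto\gamma(t)$ preserve volume.

The histories ending at a given point, read backwards, are histories of the backward process with the same weights. Their total weight is at most one. A change of variables gives $\int\mathcal P_tf\le\int f$. Jensen's inequality gives the $L^2$ bound.

On $\mathcal X_1$ we have $\chi^2\mathcal P_\delta1=\chi^2$ a.e. Therefore
$$
1-(\chi^2\mathcal P_\delta)^n1=\sum_{j=0}^{n-1}(\chi^2\mathcal P_\delta)^j(1-\chi^2),
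$$
and the integral of this function over $\mathcal X_1$ is at most $Cn\delta^2=Ct\delta$. Since $0\le(\chi^2\mathcal P_\delta)^n\le\mathcal P_t$ as positive operators and $\mathcal P_t1\le1$, both remaining assertions follow. ∎

### 4.2 Distinct histories do not meet again

We use the following form of [Ax, Theorem 3]. Let $f_1,\dots,f_m$ be complex-valued analytic functions on a connected open subset of $\mathbb R^d$. Suppose that they are linearly independent over $\mathbb Q$ modulo constants. Then the transcendence degree of $\mathbb C(f,e^f)$ over $\mathbb C$ is at least $m$ plus the generic rank of the Jacobian matrix of $f$.

We may append functions $c_jx_j$, $j\le d$, choosing the constants $c_j$ so that independence persists. Discarding their $d$ exponentials afterwards, we obtain
$$
\operatorname{trdeg}_{\mathbb C}\mathbb C(x,f,e^f)\ge d+m.\tag{9}
$$

We also need two elementary facts.

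**Lemma 4.2 (Irreducibility).** *Over any field, the Laurent polynomial $\mathfrak p(\zeta)=A_0+\sum_{k=1}^M(A_k\zeta_k+B_k\zeta_k^{-1})$ is irreducible if all $A_k,B_k$ with $k\geq1$ are non-zero and $A_1B_1\ne A_2B_2$.*

**Proof.** View $\zeta_1\mathfrak p$ as a quadratic polynomial in $\zeta_1$ over the Laurent ring of the other variables. Its extreme coefficients $A_1$ and $B_1$ are units. A factorization would give two roots that are units, say $c\zeta^m$ and $c'\zeta^{-m}$, with $cc'=B_1/A_1$. The middle coefficient would then equal $-A_1(c\zeta^m+c'\zeta^{-m})$. It contains $\zeta_2$ and $\zeta_2^{-1}$, so $A_2B_2=A_1^2cc'=A_1B_1$. This is a contradiction. ∎

**Lemma 4.3 (Mode energies on a wall).** *On a wall $\Sigma$ between $s$ and $r$, the functions $J_{s,k}$ are algebraically independent. The pair $(J_s,J_r)$ has transcendence degree at least $M+1$.*

**Proof.** By C2, there is $(q,p)\in\Sigma$ with $p$ tangent to $\Gamma$, with all $w_{s,k}\cdot p$ and $w_{r,k}\cdot p$ non-zero, and with $\nabla(U_r-U_s)(q)\ne0$. Varying $p$ shows that $dJ_s$ has rank $M$ on $\Sigma$ at this point.

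The vector $(p,-\nabla U_s(q))$ is tangent to $\Sigma$ and is annihilated by $dJ_s$. On this vector, $dJ_{r,k}$ takes the value $(w_{r,k}\cdot p)\,(w_{r,k}\cdot\nabla(U_r-U_s))\ne0$. Hence $(J_s,J_r)$ has rank at least $M+1$. ∎

A *chain* of length $n\ge1$ consists of levels $s_1,\dots,s_n$, walls $\Sigma_0,\dots,\Sigma_n$, and analytic maps $x_i:\mathcal O\to\Sigma_i$ and $\tau_i:\mathcal O\to\mathbb R\setminus\{0\}$. Here $\mathcal O\subset\Sigma_0$ is connected and open. We require the following.

- $x_0$ is the identity, and every $x_i$ is a local diffeomorphism.
- $x_i=\Phi^{s_i}_{\tau_i}(x_{i-1})$.
- $\Sigma_0$ is a wall of $s_1$, and $\Sigma_n$ is a wall of $s_n$.
- For $0<i<n$, we have $s_i\ne s_{i+1}$, and $\Sigma_i$ is a wall between these two levels.

After shrinking $\mathcal O$ and changing the parameter, any consecutive part of a chain is a chain.

**Proposition 4.4 (Chains are maximally transcendental).** *For every chain of length $n$:*

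*(a) The $nM$ functions $\nu_{s_i,k}\tau_i$ are linearly independent over $\mathbb Q$ modulo constants.*

*(b) $\operatorname{trdeg}_{\mathbb C}\mathbb C(x_0,\dots,x_n)=2M-1+n(M-1)$.*

*In particular, $x_n$ is not identically equal to $x_0$.*

**Proof.** We work in an algebraic closure of the fraction field of the analytic functions on $\mathcal O$. A bar over a subfield denotes its algebraic closure. Set
$$
\zeta_{i,k}\doteq e^{-i\nu_{s_i,k}\tau_i}=u_{s_i,k}(x_i)/u_{s_i,k}(x_{i-1}),\qquad J^{(i)}\doteq J_{s_i}(x_{i-1})=J_{s_i}(x_i).
$$
Then $\mathbb C(x_{i-1},x_i)=\mathbb C(x_{i-1},\zeta_i)$.

Write the equation of $\Sigma_i$ as $\ell_0+\sum_k\ell_k\,w_{s_i,k}\cdot(q-c_{s_i})=0$, where $\ell_k\ne0$ for $k\geq 1$ by C2. The condition $x_i\in\Sigma_i$ reads $\mathfrak p_i(\zeta_i)=0$, where
$$
\mathfrak p_i(\zeta)\doteq\ell_0+\sum_k\frac{\ell_k}{2\nu_{s_i,k}}\Big(u_{s_i,k}(x_{i-1})\,\zeta_k+\overline{u_{s_i,k}(x_{i-1})}\,\zeta_k^{-1}\Big).\tag{10}
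$$
The product of the coefficients of $\zeta_k$ and $\zeta_k^{-1}$ is a non-zero constant times $J^{(i)}_k$. By Lemmata 4.2 and 4.3, $\mathfrak p_i$ is irreducible over every field containing its coefficients.

*Step 1: (a) implies (b).* Equation (10) gives the upper bound in (b). By (9), the field $\mathbb C(x_0,\dots,x_n,\tau_1,\dots,\tau_n)$ has transcendence degree at least $2M-1+nM$. Removing the $n$ functions $\tau_i$ gives the lower bound.

*Step 2: the case $n=1$.* If (a) fails, then $\tau_1$ is constant, by C1. Differentiating the condition $\Phi^{s_1}_{\tau_1}(q,p)\in\Sigma_1$ in $p$ gives $\sin(\nu_{s_1,k}\tau_1)=0$ for all $k$. By C1 and $M\geq 2$, this forces $\tau_1=0$, which is excluded.

From now on let $n\ge2$. Assume (a) and (b) for shorter chains, and suppose that (a) fails for the given one.

*Step 3: one relation forces $M$ relations.* Let $\mathcal L$ be the $\mathbb Q$-span of the constants and of the functions $\nu_{s_i,k}\tau_i$ with $i<n$. Set
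$$
\Lambda\doteq\{m\in\mathbb Z^M:(m\cdot\nu_{s_n})\tau_n\in\mathcal L\},\qquad\mathbb F\doteq\overline{\mathbb C(x_0,\dots,x_{n-1})}.
$$
Then $\Lambda\ne\{0\}$, so $\tau_n$ is an affine combination of $\tau_1,\dots,\tau_{n-1}$. The group $\mathbb Z^M/\Lambda$ is torsion free, and $\zeta_n^m\in\mathbb F$ for $m\in\Lambda$.

Let $m^1,\dots,m^l$ represent a basis of $\mathbb Z^M/\Lambda$. Apply (9) to $-i$ times the functions $\nu_{s_i,k}\tau_i$, $i<n$, and $(m^j\cdot\nu_{s_n})\tau_n$, $j\leq l$. It shows that
$$
\mathbb F(\tau_1,\dots,\tau_{n-1})(\zeta_n^{m^1},\dots,\zeta_n^{m^l})
$$
has transcendence degree at least $2M-1+(n-1)M+l$. Without the last $l$ generators, the degree is at most $2M-1+(n-1)M$. So these $l$ generators are algebraically independent over $\mathbb F$.

Group the monomials of $\mathfrak p_n$ by the class of their exponent modulo $\Lambda$. By the independence just shown, each partial sum vanishes at $\zeta_n$.

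By (b) for the chain $(x_{n-1},x_n)$, the point $\zeta_n$ has transcendence degree $M-1$ over $\mathbb C(x_{n-1})$. Its vanishing ideal over that field is therefore generated by the irreducible polynomial $\mathfrak p_n$. So every partial sum is a multiple of $\mathfrak p_n$.

In a non-zero multiple of $\mathfrak p_n$, the highest and lowest exponents of each variable differ by at least two. Hence a non-zero partial sum contains both $\zeta_k$ and $\zeta_k^{-1}$, for every $k$. Thus $2\mathbb Z^M\subset\Lambda$, and so $\Lambda=\mathbb Z^M$.

*Step 4: the last mode energies are algebraic over the first ones.* Put
$$
\mathbb F_0\doteq\overline{\mathbb C(J^{(1)})}\ \subset\ \mathbb F_1\doteq\overline{\mathbb C(x_1,\dots,x_{n-1})},\qquad \eta_k\doteq u_{s_1,k}(x_0)\big/\sqrt{2J_k^{(1)}} .
$$
The condition $x_0\in\Sigma_0$ is a non-trivial equation $A_0+\sum_kA_k(\eta_k+\eta_k^{-1})=0$ with coefficients in $\mathbb F_0$. So $\eta$ has transcendence degree at most $M-1$ over $\mathbb F_0$. Moreover, $\zeta_{1,k}\eta_k\in\mathbb F_1$, and $\zeta_{i,k}\in\mathbb F_1$ for $1<i<n$.

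By Step 3, a positive power of each $\zeta_{n,k}$ is therefore an element of $\mathbb F_1$ times a monomial in $\eta$. Extracting roots, we can write $\zeta_{n,k}=\rho_k\tilde\zeta_k$, where $\rho_k\in\mathbb F_1^\times$ and $\tilde\zeta_k$ is algebraic over $\mathbb F_0(\eta)$.

It follows that $\tilde\zeta$ is a zero of an irreducible Laurent polynomial $\mathfrak q$ over $\mathbb F_0$. This polynomial stays irreducible over $\mathbb F_1$, because $\mathbb F_0$ is algebraically closed.

On the other hand, by (b) for $(x_1,\dots,x_n)$, the point $\tilde\zeta$ has transcendence degree $M-1$ over $\mathbb F_1$. Its vanishing ideal over $\mathbb F_1$ is thus generated by $\mathfrak p_n(\rho_1\zeta_1,\dots,\rho_M\zeta_M)$. This polynomial and $\mathfrak q$ consequently differ by a unit, and the ratios of its coefficients lie in $\mathbb F_0$.

In the product of the coefficients of $\zeta_k$ and $\zeta_k^{-1}$, the factor $\rho_k$ cancels. We conclude that $J^{(n)}_k/J^{(n)}_1\in\mathbb F_0$ for all $k$. Conservation of energy gives $\sum_kJ_k^{(n)}\in\mathbb F_0$, and this sum is not zero. Hence $J^{(n)}_k\in\mathbb F_0$ for all $k$.

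*Step 5: contradiction.* Let $\mathbb F_2\doteq\overline{\mathbb C(x_0,\dots,x_{n-2})}$. This field contains $\mathbb F_0$. It therefore contains both $J^{(n)}=J_{s_n}(x_{n-1})$ and $J^{(n-1)}=J_{s_{n-1}}(x_{n-1})$. By Lemma 4.3, $x_{n-1}$ has transcendence degree at most $(2M-1)-(M+1)=M-2$ over $\mathbb F_2$. By (b) for shorter chains, this degree is $M-1$.

This contradiction proves (a), and Step 1 gives (b). The last assertion follows because (b) shows that $x_n$ has transcendence degree $M-1\ge1$ over the preceding points. ∎

**Theorem 4.5 (No recombination).** *Fix $t>0$. For almost every $y\in\mathcal X$, distinct histories of duration $t$ from $y$ have distinct end points in $\mathcal X$.*

**Proof.** Suppose not. By countability and analyticity, two distinct local families of histories then have the same end point on an open set of initial points.

Let $x_0$ be the crossing point at which they first choose different levels. Now follow both histories backwards from their common end. They agree until a crossing point at which they arrive on different levels. This crossing is later than $x_0$. By C2, it lies on a wall between the two incoming levels.

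Travel from $x_0$ to this point along the first history, and return to $x_0$ along the second. Record only the points where the level changes, together with the final point.

The map from the initial point to $x_0\in\Sigma_0$ is open. By transversality, the recorded points are local analytic diffeomorphisms as functions of $x_0$. They form a chain with $x_n\equiv x_0$, which contradicts Proposition 4.4. ∎

### 4.3 Mixing

**Theorem 4.6 (Mixing on energy shells).** *Assume Condition 2.1, and let $e_1>e_0$. For every $f\in\mathcal H\doteq L^2(\{e_0<E<e_1\})$, the function $\mathcal P_tf$ converges weakly to $y\mapsto\mu_{E(y)}(f)$ as $t\to\infty$.*

**Proof.** *Step 1: reduction to the isometric part.* This step is a standard argument for contractions; compare [Fo]. Let
$$
\mathcal I\doteq\{g\in\mathcal H:\|\mathcal P_tg\|=\|g\|\text{ for all }t\geq0\}=\bigcap_{t\geq 0}\ker(1-\mathcal P_t^*\mathcal P_t).
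$$
This is a closed subspace, invariant under $\mathcal P_t$. For each $\tau\ge0$,
$$
\|(1-\mathcal P_\tau^*\mathcal P_\tau)^{1/2}\mathcal P_tf\|^2=\|\mathcal P_tf\|^2-\|\mathcal P_{t+\tau}f\|^2\longrightarrow0\qquad(t\to\infty).
$$
So all weak limit points of $\mathcal P_tf$ lie in $\mathcal I$. Functions of $E$ are fixed by the contraction $\mathcal P_t$, and hence by $\mathcal P_t^*$. It therefore suffices to show that $\mathcal I$ contains only functions of $E$.

*Step 2: reduction to eigenfunctions.* Let $g\in\mathcal I$. Equality in Jensen's inequality shows that, for a.e. $y$, the value $g(\gamma(t))$ is the same for all histories of positive weight. For a.e. $y$, the path that never changes level is such a history. So $\mathcal P_t$ coincides on $\mathcal I$ with the unitary group $g(x,s)\mapsto g(\Phi_t^sx,s)$.

This group has pure point spectrum. Its spectral projections are strong limits of averages over positive times, so they preserve $\mathcal I$. We may thus assume that $g$ is an eigenfunction, with some frequency $\nu$. By C1 and Fourier expansion in the angles,
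$$
g(x,s)=F_s(J_s)\prod_k\big(u_{s,k}/|u_{s,k}|\big)^{m_{s,k}},\qquad m_s\in\mathbb Z^M,\quad m_s\cdot\nu_s=\nu .
$$
If no such $m_s$ exists, then $g(\cdot,s)=0$. We extend $g$ by zero above the energy $e_1$.

Let $\Sigma$ be an effective wall between $s$ and $r$. At almost every point of $\Sigma$, both choices have positive probability. Comparing the two histories with one crossing, in flow-box coordinates, gives
$$
g(x,s)=g(x,r)\qquad\text{for a.e. }x\in\Sigma\cap\{E_s>e_0\}.\tag{11}
$$
By C3, $|g|$ is a function of $E$. If $\nu=0$, then all $m_s$ vanish, and C3 shows that $g$ itself is a function of $E$.

*Step 3: there are no other frequencies.* Suppose that $\nu\ne0$ and $g\ne0$. Then $g$ is non-zero on a subset of $\Sigma$ of positive measure.

The map $p\mapsto-p$ preserves $\Sigma$, $J_s$ and $J_r$, and it conjugates all amplitudes. Dividing (11) by its image under this map gives
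$$
\prod_k(u_{s,k}/\bar u_{s,k})^{m_{s,k}}=\prod_k(u_{r,k}/\bar u_{r,k})^{m_{r,k}}
$$
on a subset of $\Sigma$ of positive measure. This is therefore an identity of rational functions on $\Sigma$.

By C2, the $2M$ functions $u_{s,k},\bar u_{s,k}$ are non-constant, affine and pairwise non-proportional on $\Sigma$. Since $m_s\ne0$, unique factorization shows that some $u_{s,k}$ is proportional on $\Sigma$ to some $u_{r,j}$ or $\bar u_{r,j}$. Then $J_{s,k}$ is a constant multiple of $J_{r,j}$ on $\Sigma$. As $\Sigma$ is effective, $J_{s,k}$ would be a function of $E_s$. This is false for $M\ge2$. ∎

## 5 The Quantum Dynamics

### 5.1 Wave packets

A *packet* at $(x,s)$ is a vector $|s\rangle\otimes W(x)f$, where the profile $f$ is a Schwartz function independent of $\hbar$. The next two lemmata are a simple version of the analysis in [HJ]. We prove them in the form that we need.

Let $x(t)=(q(t),p(t))$ be a trajectory of $\Phi^s$. Write a solution of $i\hbar\dot\psi=K_\hbar\psi$ as $\psi=e^{i\vartheta(t)}W(x(t))u(t)$. Conjugation by $W(x)$ shifts $(Q,P)$ by $x/\sqrt\hbar$. For a suitable real $\vartheta$, Taylor's formula therefore gives the exact equation
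$$
i\dot u=\big(\hbar^{-1}d(t)+\hbar^{-1/2}B(t)+G\big)u,\tag{12}
$$
where
$$
\begin{aligned}
d(t)&\doteq\mathrm{diag}_r\big((U_r-U_s)(q(t))\big),\\
B(t)&\doteq\mathrm{diag}_r\big(\nabla(U_r-U_s)(q(t))\cdot Q\big)+V(x(t))-V_{ss}(x(t)),\\
G&\doteq\mathrm{diag}_r\big(\tfrac12P^2+\tfrac12Q\cdot U_r''Q\big)+V(Q,P)-V(0)+V_0 .
\end{aligned}
$$
The entries $d_s$ and $B_{ss}$ vanish. The entry $G_{ss}$ is a shifted harmonic oscillator, so $e^{-itG_{ss}}$ preserves the Schwartz space.

**Lemma 5.1 (Between crossings).** *Suppose that, on a compact time interval, $x(t)$ meets walls of $s$ at most at the end points, and does so outside $\mathcal S$. Let $\rho(t)$ be the minimum of $1$ and the distance from $t$ to these crossing times. Let $f$ be a Schwartz function, and put $f_t\doteq e^{-itG_{ss}}f$.*

*If $R\geq1$ and $\rho(t),\rho(t')\ge R\sqrt\hbar$, then the propagator of (12) from $t'$ to $t$ maps $|s\rangle\otimes f_{t'}$ to $e^{i\theta}|s\rangle\otimes f_t+O(1/R)$. Here $\theta$ is real, and the error is uniform in $\hbar$.*

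**Proof.** We have $|d_r(t)|\ge\rho(t)/C$ for $r\ne s$. Let $d^{-1}$ be the inverse of $d$ on $|s\rangle^\perp$, extended by zero. Put
$$
u_0\doteq|s\rangle\otimes f_t,\qquad u_1\doteq-d^{-1}Bu_0,\qquad u_2\doteq-d^{-1}(Gu_0+Bu_1),\qquad\dot\theta\doteq\sum_{r\ne s}\frac{|V_{rs}(x(t))|^2}{d_r(t)}.
$$
The component of $Bu_1$ along $|s\rangle$ is $-\dot\theta u_0$.

Insert $e^{i\theta}(u_0+\sqrt\hbar\,u_1+\hbar u_2)$ into (12). The terms of order $\hbar^{-1}$, $\hbar^{-1/2}$ and $1$ cancel. Up to the phase, the residual is
$$
(i\partial_t-\dot\theta-G)(\sqrt\hbar\,u_1+\hbar u_2)-\sqrt\hbar\,Bu_2=O(\sqrt\hbar\,\rho^{-2}+\hbar\rho^{-3}).
$$
Its integral over $\{\rho\ge R\sqrt\hbar\}$ is $O(1/R)$. On this set, $\sqrt\hbar\,u_1+\hbar u_2=O(1/R)$ as well. Duhamel's formula concludes the proof. ∎

We recall the Landau–Zener asymptotics [Zen]; see also [HJ, FG]. Let $b\ne0$ be real and $\gamma\in\mathbb C$. Let $\mathcal U(\tau,\tau')$ be the propagator of
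$$
i\partial_\tau v=\begin{pmatrix}0&\bar\gamma\\ \gamma&b\tau\end{pmatrix}v .
$$
Put $\mathcal D(\tau)\doteq\mathrm{diag}\big(|\tau|^{i|\gamma|^2/b},\,e^{-ib\tau^2/2}|\tau|^{-i|\gamma|^2/b}\big)$. Then
$$
\mathcal D(\tau)^{-1}\,\mathcal U(\tau,\tau')\,\mathcal D(\tau')\longrightarrow S\qquad(\tau\to+\infty,\ \tau'\to-\infty),\tag{13}
$$
where $S$ is unitary and $|S_{11}|^2=e^{-2\pi|\gamma|^2/|b|}$.

**Lemma 5.2 (Through a crossing).** *Let $x_*\notin\mathcal S$ lie on a wall between $s$ and $r$, let $f$ be a Schwartz function, and put $t_R\doteq R\sqrt\hbar$. There is a Schwartz function $f'$, independent of $R$ and $\hbar$, with $\|f'\|=\|f\|$ and the following property. The evolution over time $2t_R$ maps $|s\rangle\otimes W(\Phi^s_{-t_R}x_*)f$ to*
$$
e^{i\theta}\sqrt{\varpi(x_*)}\;|s\rangle\otimes W(\Phi^s_{t_R}x_*)f+e^{i\theta'}\sqrt{1-\varpi(x_*)}\;|r\rangle\otimes W(\Phi^r_{t_R}x_*)f',
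$$
*for some real $\theta,\theta'$. The error tends to zero when first $\hbar\to0$ and then $R\to\infty$.*

**Proof.** Use (12) with $x(0)=x_*$, and put $t=\sqrt\hbar\,\tau$. The generator becomes
$$
\hbar^{-1/2}d(\sqrt\hbar\,\tau)+B(\sqrt\hbar\,\tau)+\sqrt\hbar\,G .
$$
We have $d_r(t)=bt+O(t^2)$, with $b=p_*\cdot\nabla(U_r-U_s)(q_*)\ne0$. Set $\gamma\doteq V_{rs}(x_*)$ and $L\doteq B_{rr}(0)$. The operator $L$ is multiplication by a real affine function of $Q$. Define
$$
v(\tau)\doteq\mathcal U(\tau+L/b,\,-R+L/b)\,(|s\rangle\otimes f),
$$
with values in the components $s$ and $r$. By Duhamel's formula, all derivatives of this matrix with respect to the value of $L$ are bounded for $|\tau|\le R$. So $v(\tau)$ is bounded in the Schwartz space there.

Let $\pi$ be the projection onto the remaining components. On these, $d(0)$ is invertible by C2. The function $v-\sqrt\hbar\,d(0)^{-1}\pi B(0)v$ solves the rescaled equation up to a residual $O_R(\sqrt\hbar)$. Therefore the solution with initial value $|s\rangle\otimes f$ converges to $v(R)$ at $\tau=R$, as $\hbar\to0$.

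By (13) and dominated convergence, as $R\to\infty$,
$$
v(R)=S_{11}|s\rangle\otimes f+e^{i\theta_R}S_{21}|r\rangle\otimes e^{-iRL}f'+o(1),\qquad f'\doteq e^{-iL^2/2b}f .
$$
Up to a phase, $e^{-iRL}$ equals $W(0,-t_R\nabla(U_r-U_s)(q_*))$. Moreover,
$$
\Phi^r_{t_R}x_*-\Phi^s_{t_R}x_*=\big(0,-t_R\nabla(U_r-U_s)(q_*)\big)+O(R^2\hbar).
$$
The Weyl relations and strong continuity of Weyl operators now give the assertion. ∎

**Proposition 5.3 (Sum over histories).** *Suppose that there are finitely many paths of duration $t$ from $y$, and that all of them are histories. Then $e^{-itK_\hbar/\hbar}$ maps a packet at $y$ with normalized profile to*
$$
\sum_\gamma e^{i\theta_\gamma(\hbar)}\sqrt{p_\gamma}\,\Psi_\gamma+o(1)\qquad(\hbar\to0),
$$
*where $\Psi_\gamma$ is a packet at $\gamma(t)$ with normalized profile.*

**Proof.** Consider first a single crossing. Use Lemma 5.1 until time $t_R$ before the crossing, then Lemma 5.2, and then Lemma 5.1 on both outgoing levels. The final profiles do not depend on $R$ or $\hbar$. The error, minimized over the two phases, has an upper limit as $\hbar\to0$ that tends to zero as $R\to\infty$. That upper limit does not depend on $R$, so it vanishes. The general case follows by linearity and induction on the largest number of crossings. ∎

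### 5.2 The classical limit for all finite times

**Theorem 5.4 (Correspondence principle).** *Let $f$ be bounded and continuous on $\mathcal X$, and let $t\ge0$. As $\hbar\to0$, the function*
$$
y\mapsto\big\langle\psi_y,\,e^{itK_\hbar/\hbar}\,\mathrm{Op}_\hbar(f)\,e^{-itK_\hbar/\hbar}\psi_y\big\rangle
$$
*converges to $\mathcal P_tf$ in $L^1(\mathcal X_1)$, for every $e_1$.*

**Proof.** *Step 1: observables on packets.* If $\Psi$ is a packet at $y$, then
$$
\mathrm{Op}_\hbar(f)\Psi=f(y)\Psi+o(1).\tag{14}
$$
Indeed, conjugation by $W(x)$ turns $\mathrm{Op}_\hbar(f)$ into $\mathrm{Op}_1(f(x+\sqrt\hbar\,\cdot))$, and dominated convergence applies. In particular, packets at distinct points of $\mathcal X$ are asymptotically orthogonal. This also settles the case $t=0$.

*Step 2: removing the singular set.* We use a union bound of the type found in [Se]. For operators $0\le A_j\le1$,
$$
\|\psi-A_{n-1}\cdots A_0\psi\|^2\le\sum_{j=0}^{n-1}\langle\psi,(1-A_j)\psi\rangle.\tag{15}
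$$
This follows by induction from the identity $\psi-A\psi'=(1-A)\psi+A(\psi-\psi')$ and the inequality
$$
\|(1-A)\psi+A\psi''\|^2\le\langle\psi,(1-A)\psi\rangle+\langle\psi'',A\psi''\rangle .
$$

Let $\delta=t/n$ and $\mathsf U\doteq e^{-i\delta K_\hbar/\hbar}$. Let $\Pi\doteq\mathrm{Op}_\hbar(\chi)$, with $\chi$ as in (7). Apply (15) with $A_j=\mathsf U^{-j}\Pi\mathsf U^j$ and $\psi=\psi_y$, and integrate over $y$. We obtain, uniformly in $\hbar$,
$$
\int_{\mathcal X}\|\mathsf U^n\psi_y-(\mathsf U\Pi)^n\psi_y\|^2dy\le n(2\pi\hbar)^M\,\mathrm{Tr}(1-\Pi)=nD\int(1-\chi)\,dx\le C\delta.\tag{16}
$$

*Step 3: conclusion.* For a.e. $y\in\mathcal X_1$, apply (14) and Proposition 5.3 alternately. They show that $(\mathsf U\Pi)^n\psi_y$ is, up to $o(1)$, a finite sum of packets. These are indexed by histories $\gamma$, are located at $\gamma(t)$, and have norms $\sqrt{p_\gamma}\prod_{j=0}^{n-1}\chi(\gamma(j\delta))$.

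By Theorem 4.5, their locations are distinct for a.e. $y$. Hence (14) gives
$$
\big\langle(\mathsf U\Pi)^n\psi_y,\mathrm{Op}_\hbar(f)(\mathsf U\Pi)^n\psi_y\big\rangle\longrightarrow(\chi^2\mathcal P_\delta)^nf(y).
$$
The convergence is bounded, so it holds in $L^1(\mathcal X_1)$. By (8) and (16), the $L^1(\mathcal X_1)$-distance in the theorem has upper limit at most $C\sqrt\delta$. Now let $\delta\to0$. ∎

### 5.3 Eigenvectors

**Proof of Theorem 3.1 (i).** Write $m_j(A)\doteq\langle\psi_j,\mathrm{Op}_\hbar(A)\psi_j\rangle$.

*Step 1: a priori bounds.* The last two terms of (3) are $O(\sqrt\hbar)$ relative to the first one, both as operators and as forms. The min-max principle gives $\#\{j:e_j\in I\}\sim c_I\hbar^{-M}$, with $c_I>0$. For $e_j\in I$ we also get
$$
\|\hbar(\mathrm N+1)\psi_j\|\le C,\qquad\big\|\big(E_s(\sqrt\hbar Q,\sqrt\hbar P)-e_j\big)\psi_{j,s}\big\|\le C\sqrt\hbar ,
$$
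where $\psi_{j,s}$ is the $s$-th component of $\psi_j$.

The anti-Wick quantization of $(E_s-e)^2$ differs from $(E_s(\sqrt\hbar Q,\sqrt\hbar P)-e)^2$ by $\hbar$ times a polynomial of degree at most two in $(\sqrt\hbar Q,\sqrt\hbar P)$, with bounded coefficients. Therefore
$$
m_j\big((E-e_j)^2\big)\le C\hbar,\qquad m_j(|x|^4)\le C\qquad(e_j\in I).\tag{17}
$$

*Step 2: diagonal observables.* Let $f\in C_c(\{E>e_0\})$ be real, and put $g(y)\doteq f(y)-\mu_{E(y)}(f)$. Then $g\in C_c(\{E>e_0\})$, and $g$ has mean zero on every energy shell.

Let $Y_T$ be the average of $e^{itK_\hbar/\hbar}\mathrm{Op}_\hbar(g)e^{-itK_\hbar/\hbar}$ over $t\in[0,T]$. Its diagonal matrix elements in the eigenbasis are $m_j(g)$. By cyclicity of the trace and Theorem 5.4,
$$
\limsup_{\hbar\to0}(2\pi\hbar)^M\sum_j|m_j(g)|^2\le\lim_{\hbar\to0}(2\pi\hbar)^M\,\mathrm{Tr}(Y_T^2)=\frac1{T^2}\int_0^T\!\!\int_0^T\langle g,\mathcal P_{|t-t'|}g\rangle\,dt\,dt' .
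$$
By Theorem 4.6, the right-hand side tends to zero as $T\to\infty$.

By (17), $m_j(f)-m_j(g)-\mu_{e_j}(f)\to0$, uniformly for $e_j\in I$. This proves the assertion for $f$. An energy cutoff and (17) extend it to all bounded continuous diagonal observables.

*Step 3: off-diagonal observables.* Let $A$ have a single non-zero entry, at position $(s,r)$ with $s\ne r$. Let $0\le\theta\le1$ be continuous, equal to $1$ where $|U_s-U_r|\le c$ and to $0$ where $|U_s-U_r|\ge2c$.

Positivity of the Husimi measure gives $|m_j(\theta A)|\le\|A\|_\infty\,m_j(\theta)$. By Step 2, the mean square of $m_j(\theta)$ has upper limit at most $\sup_{e\in I}\mu_e(\theta)^2$. This bound tends to zero with $c$.

Where $\theta\ne1$, one of $|E_s-e_j|$ and $|E_r-e_j|$ is at least $c/2$. The Cauchy–Schwarz inequality and (17) then give $m_j((1-\theta)A)=O_c(\sqrt\hbar)$. Since $\mu_e(A)=0$, the proof is complete. ∎

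## 6 Application to the Spin-Boson Models

### 6.1 The fixed Hamiltonian

**Proof of Theorem 3.2.** *Step 1: conditions C1 and C2.* The Hessians of (4) are $\mathrm{diag}(\omega_k^2)\pm\kappa\,\mathsf C$, where $\mathsf C_{jk}=\alpha_j\beta_k+\alpha_k\beta_j>0$. For small $|\kappa|$, the $\nu_{\pm,k}$ and $w_{\pm,k}$ are analytic in $\kappa$. At $\kappa=0$ they equal $\omega_k$ and the standard basis vectors.

For $m\in\mathbb Z^M\setminus\{0\}$, the analytic function $m\cdot\nu_\pm(\kappa)$ is non-zero at $\kappa=0$. So C1 holds outside a countable set. The walls are $\{\alpha\cdot q=0\}$ and $\{\beta\cdot q=0\}$. Since all $\alpha_k,\beta_k$ are positive, C2 holds for small $\kappa>0$.

*Step 2: a dense group of reflections.* First-order perturbation theory gives, for $k\ge2$,
$$
w_{-,1}\cdot w_{+,k}=\frac{2\kappa\,\mathsf C_{1k}}{\omega_k^2-\omega_1^2}+O(\kappa^2).
$$
This function of $\kappa$ is not constant. Outside a further countable set, the angles between these vectors are thus irrational multiples of $\pi$.

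Let $\mathcal G$ be the closed group generated by the reflections in the hyperplanes $w_{\pm,k}^\perp$. It contains all rotations in the planes spanned by $w_{-,1}$ and $w_{+,k}$, $k\ge2$. For small $\kappa$, the vectors $w_{-,1},w_{+,2},\dots,w_{+,M}$ form a basis. So the Lie algebra of $\mathcal G$ contains $w_{-,1}\wedge\mathbb R^M$, which generates $\mathfrak{so}(M)$. Hence $\mathcal G=O(M)$.

*Step 3: condition C3, with $e_0=0$.* Since some $X_k$ is not diagonal, $V_{+-}$ is a non-zero linear form. The two walls span $\mathbb R^{2M}$, so $V_{+-}$ does not vanish identically on one of them, say $\Sigma=\Gamma\times\mathbb R^M$. This wall meets all energy shells.

Suppose that $F_+(J_+)=F_-(J_-)$ a.e. on $\Sigma$. For a.e. $q\in\Gamma$, this function of $p$ is invariant, almost everywhere, under all the above reflections. It is then invariant under $\mathcal G$, and so it is radial. Therefore $F_+(J)$ depends only on $\sum_kJ_k$, almost everywhere on the orthant
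$$
\{J:\ J_k>\tfrac12\nu_{+,k}^2(w_{+,k}\cdot q)^2\text{ for all }k\}.
$$
Along a sequence of such points $q\to0$, these orthants exhaust $(0,\infty)^M$. So $F_+(J_+)$ is a function of $E_+$. The same argument applies to $F_-$, and the two functions agree by the identity on $\Sigma$. Thus $\Sigma$ is effective.

*Step 4: rescaling.* Theorem 3.1 now applies to $K_\hbar=\hbar\mathrm H_\kappa$. Its second assertion is the claimed relaxation.

For the first assertion, take $I=[1,2]$ and $e_j=\hbar\lambda_j$. By homogeneity,
$$
\mathrm{Op}_{1/\lambda_j}(A)=\mathrm{Op}_\hbar\big(A(\cdot/\sqrt{e_j})\big),\qquad\mu_e\big(A(\cdot/\sqrt e)\big)=\mu_1(A).
$$
If $A$ is continuous with compact support, the dilates $A(\cdot/\sqrt e)$, $e\in I$, form a compact set in the supremum norm. Theorem 3.1 (i) therefore shows that the mean of
$$
|\langle\psi_j,\mathrm{Op}_{1/\lambda_j}(A)\psi_j\rangle-\mu_1(A)|^2
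$$
over $\lambda_j\in[\hbar^{-1},2\hbar^{-1}]$ tends to zero.

Sum over dyadic windows and apply Chebyshev's inequality. A diagonal argument over a countable dense set of observables then gives a subsequence of density one that works for all such $A$. By (17) the measures are tight, so the convergence extends to bounded continuous $A$. ∎

**Proof of Corollary 3.3.** The operator $\tilde{\mathrm N}\doteq\mathrm U^*\mathrm N\mathrm U$ commutes strongly with $\mathrm H_\kappa$, whose eigenspaces are finite dimensional. Choose a joint eigenbasis $(\psi_j)$. Since $\tilde{\mathrm N}\psi_j$ is a multiple of $\psi_j$,
$$
\|(\tilde{\mathrm N}-\mathrm N)\psi_j\|^2\ge\|(\mathrm N+1)\psi_j\|^2-\langle\psi_j,(\mathrm N+1)\psi_j\rangle^2 .
$$
Let $\mathfrak n(x)\doteq\sum_k|z_k|^2$ and $\hbar=1/\lambda_j$. Then
$$
\mathrm{Op}_\hbar(\mathfrak n)=\hbar(\mathrm N+M),\qquad\mathrm{Op}_\hbar(\mathfrak n^2)=\hbar^2(\mathrm N+M)(\mathrm N+M+1).
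$$
Follow the subsequence of Theorem 3.2. By the moment bound in (17), $\hbar\langle\psi_j,(\mathrm N+1)\psi_j\rangle\to\mu_1(\mathfrak n)$. By lower semicontinuity, $\liminf\hbar^2\|(\mathrm N+1)\psi_j\|^2\ge\mu_1(\mathfrak n^2)$. The assertion follows with
$$
c(\kappa)^2\doteq1-\mu_1(\mathfrak n)^2/\mu_1(\mathfrak n^2).
$$

At $\kappa=0$ we have $\mathfrak n=\sum_kJ_k/\omega_k$, and $J$ is uniformly distributed on the simplex $\sum_kJ_k=1$. Its moments are $\mu_1(J_k)=1/M$ and $\mu_1(J_kJ_l)=(1+\delta_{kl})/(M(M+1))$. They give the stated limit, which is positive because the $\omega_k$ are distinct. ∎

### 6.2 The linear model

**Proof of Theorem 3.4.** For (5) we have $\nu_{s,k}=\omega_k$, and the $w_{s,k}$ form the standard basis. So C1 holds. The wall between $s$ and $r$ is
$$
\Gamma=\Big\{q:\ \sum_k\sqrt{2\omega_k}\,\delta_k\,q_k=0\Big\},\qquad\delta\doteq\xi_s-\xi_r .
$$
The assumptions on the points $\xi_s$ give C2. It remains to show that this wall is effective when $h_{sr}\ne0$.

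Fix $J\in(0,\infty)^M$ with $\sum_kJ_k=e+b_s$. There is a point of $\Sigma$ with $J_s=J$ and all $p_k>0$ if and only if $\Gamma$ meets the open box $\{|q_k-c_{s,k}|<\sqrt{2J_k}/\omega_k\}$. Since $c_{s,k}=-\sqrt{2\omega_k}\,\xi_{s,k}/\omega_k^2$, this means that
$$
\sum_k|\delta_k|\sqrt{J_k/\omega_k}>\Big|\sum_k\delta_k\,\xi_{s,k}/\omega_k\Big|.\tag{18}
$$
The left-hand side is at least $\sqrt{e+b_s}\,\min_k|\delta_k|/\sqrt{\omega_k}$. So (18) holds for every $J$ when $e>e_0$. The same is true with $s$ and $r$ exchanged.

The difference $J_{r,k}-J_{s,k}$ is an affine function of $q_k$ alone, with non-zero slope. Hence $(J_s,J_r)$ maps $\Sigma\cap\{p_k>0\text{ for all }k\}$ diffeomorphically onto an open subset $\mathcal O$ of the hyperplane of pairs $(J,J')$ with equal energy. At each energy $e>e_0$, the slice of $\mathcal O$ is an open subset of a product of two open simplices. By (18), it projects onto both of them.

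Suppose that $F_s(J)=F_r(J')$ a.e. on $\mathcal O$ above $e_0$. By Fubini's theorem, for a.e. $e>e_0$ both functions are almost everywhere locally constant on their simplices. The simplices are connected, so both functions are a.e. constant there, and the constants agree. This proves C3, and Theorem 3.1 applies. ∎

**Remark 6.1 (Sharpness of the threshold).** Consider the standard spin-boson model at an energy $e\in(-b,e_0)$. The reverse of (18) holds strictly when $J$ is close to the vertex at which $g_k^2/\omega_k$ is smallest. The corresponding tori never meet the wall, and paths starting on them stay on them. Theorem 5.4 does not use C3, so it applies at these energies. It shows that the conclusion of Theorem 3.1 (ii) fails for densities supported on these tori. Hence $e_0$ cannot be lowered in that assertion.
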